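\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\CC}{\mathcal C}
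\newcommand{\D}{\mathcal D}\newcommand{\E}{\mathcal E}\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}\newcommand{\LL}{\mathcal L}\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathcal Q}\newcommand{\T}{\mathcal T}\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}
\newcommand{\fL}{\mathfrak L}\newcommand{\bM}{\mathbf M}\newcommand{\bH}{\mathbf H}
\newcommand{\RG}{\mathbf R\Gamma}\newcommand{\Kn}{K_{\mathrm{num}}}

\begin{document}

\title[Stability conditions on powers of an elliptic curve]
{Tate Degenerations and Bridgeland Stability Conditions on Powers of an Elliptic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the whole space of Bridgeland stability conditions on $E^n$, for every $n$, when $E$ is a complex elliptic curve with transcendental $j$-invariant. It is the universal cover of the domain $\U^+(n)$ of primitive $n$-forms which vanish on no Lagrangian subspace, as conjectured by Kontsevich. The proof rests on a Bogomolov-Gieseker type inequality, which we obtain by degenerating $E$ and applying the compactness theorem for integral currents.
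\end{abstract}

\maketitle

\section*{Introduction}

Bridgeland \cite{Bri1} attached to a triangulated category a complex manifold of stability conditions. In dimension three and above, abelian varieties have been the main testing ground for the theory. Maciocia and Piyaratne \cite{MP1} realized the central charge $-\int e^{-B-i\omega}\ch$, for one pair $(\omega,B)$, on a principally polarized abelian threefold of Picard rank one. They used Fourier-Mukai transforms to prove the Bogomolov-Gieseker (B-G) type inequality proposed in \cite{BMT}. Their theorem was extended to the other pairs in \cite{MP2} and to all abelian threefolds in \cite{BMS,OPT}, and for their threefold the whole manifold is now known \cite{BMS,FLZ}. Existence in higher dimensions is also settled \cite{Liu,Li,LLL,Che}.

The question left by these results is which central charges occur. There is a precise prediction for $E^n$, where $E$ is an elliptic curve without complex multiplication. Here the numerical Grothendieck group $\Kn(E^n)$ has rank $\frac1{n+2}\binom{2n+2}{n+1}$, so for large $n$ the charges $-\int e^{-B-i\omega}\ch$ form a very small part of the picture. Let $\fL\subset\Kn(E^n)_\R$ be the closure of the set of real multiples of the classes $e^B$, for real divisor classes $B$. Let $\U(n)$ be the set of homomorphisms $Z:\Kn(E^n)\to\C$ with no zero on $\fL\setminus0$. Mirror symmetry identifies $\U(n)$ with the set of primitive complex $n$-forms on $\R^{2n}$ which vanish on no Lagrangian subspace. It has two components \cite{Hai,HS}, and $\U^+(n)$ is the one containing the charges $-\int e^{-B-i\omega}\ch$.

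Write $\Stab(E^n)$ for the space of numerical stability conditions with the support property on all of $\Kn(E^n)$. Kontsevich conjectured that the universal cover of $\U^+(n)$ is a component of $\Stab(E^n)$. This is due to Bridgeland for $n\le2$ \cite{Bri1,Bri2}. Haiden and Sung \cite{HS} proved it for $n=3$ and left $n\ge4$ open. We prove the following.

\begin{thmA}
Let $E$ be a complex elliptic curve with transcendental $j$-invariant and let $n\ge1$. Then $\sigma\mapsto(Z_\sigma,\phi_\sigma(\OO_x))$ is an isomorphism from $\Stab(E^n)$ onto
\[
\widetilde\U=\{(Z,\phi)\in\U^+(n)\times\R:\ Z(\OO_x)\in\R_{>0}e^{i\pi\phi}\},
\]
which is the universal cover of $\U^+(n)$.
\end{thmA}

\begin{corB}
Let $\sigma\in\Stab(E^n)$ and let $F$ be $\sigma$-semistable. Then $\ch(F)$ is a finite sum of classes $\ell\in\fL$ with $Z_\sigma(\ell)\in\R_{>0}Z_\sigma(F)$.
\end{corB}

The corollary gives exactly the linear inequalities that one would obtain by integrating over a special Lagrangian mirror of $F$. Our method needs $E$ to degenerate. We therefore do not treat the countably many curves without complex multiplication whose $j$-invariant is algebraic.

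We identify $E$ with a Tate curve and consider finer and finer toric models of $E^n$. Their torsion complexes have a limit $\D$, a normed triangulated category (section 2). The stability conditions of \cite{Li,LLL} give a pair of hearts in $\D$. In section 3 we show that this pair can be deformed throughout $\U^+(n)$, provided that a B-G type inequality holds whose constant depends only on the central charge. Sections 4 and 5 prove that inequality. An object of $\D$ of finite size has a Legendrian cycle, and the mass of the object controls the tangent planes of the cycle. Section 6 carries the hearts back to $E^n$.

Several ideas are borrowed. Rescaling by isogenies is the method of \cite{BMS}, and deforming one part of the central charge at a time follows \cite{Bay}. Section 4 uses the coherent-constructible correspondence \cite{Bon,FLTZ} and Tamarkin's translation maps \cite{Tam}. A conjectural description of stability through singular supports is given in \cite{HKKP}.

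\section*{Notation}

\begin{enumerate}
\item $\Sym$ is the space of real symmetric $n\times n$ matrices, and $\Pol$ is the space of real polynomials of degree $\le n$ on $\Sym$.
\item The letter $w$ runs through the vectors $e_i$ and $e_i-e_j$, $i<j$. The matrices $ww^t$ form a basis of the lattice $\Sym_\Z$. For $a=\sum n_www^t\in\Sym_\Z$ put $h_a(x)=\sum n_w\binom{w\cdot x}{2}$. Let $\Sym_+$ be the set of such $a$ with all $n_w>0$, and let $a_0=\sum ww^t$.
\item For a $\C[[T]]$-module $H$ of finite length, $\gen H$ is the minimal number of generators and $\gen_\lambda H=\gen(T^\lambda H)$. These numbers do not increase on passing to subquotients. If $H'\to H\to H''$ is exact then $\gen_{\lambda+\lambda'}H\le\gen_\lambda H'+\gen_{\lambda'}H''$.
\item All functors are derived. The amplitude of a complex is an interval containing the degrees of its cohomology sheaves. The constants $C$ may change from line to line, but never depend on the index $m$ introduced below.
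\end{enumerate}

\section{Preliminaries}

\subsection{Central charges on $E^n$}
Let $E$ have no complex multiplication. For $a\in\Sym_\Z$ put $L_a=\bigotimes w^*\OO_E(3\cdot0)^{n_w}$ and $v(F)(a)=\chi(F\otimes L_a)$. The $L_a$ span $\Kn(E^n)_\R$ (see \cite[\S2]{HS}), and $v(L_b)(a)=3^n\det(a+b)$. So $v$ embeds $\Kn(E^n)_\R$ in $\Pol$, and identifies $\fL$ with the closure of the set of multiples of the polynomials $\det(\,\cdot+b)$, $b\in\Sym$. On $\R^{2n}$ with coordinates $(p,x)$ define
\[
\omega_b=d(p-bx)_1\wedge\dots\wedge d(p-bx)_n .
\]
Then $\fL$ consists of the polynomials $b\mapsto\omega_b(\ell)$, where $\ell$ is a simple Lagrangian $n$-vector.

Call $Z\in\Hom_\R(\Pol,\C)$ \emph{nondegenerate} if it has no zero on $\fL\setminus0$. Then
\[
K_a(Z)=\sup_{0\ne P\in\fL}|P(a)|/|Z(P)|
\]
is finite and continuous in $Z$. We write $Z(F)$ for $Z(v(F))$. The following collects what is known in all dimensions.

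\begin{prop}\label{known}
The map in Theorem A is an open embedding of $\Stab(E^n)$ into $\widetilde\U$, and $\widetilde\U$ is contractible.
\end{prop}
\begin{proof}
Skyscraper sheaves are stable of a common phase, and simple semihomogeneous bundles are stable, for every $\sigma$ \cite[Theorem 1.1, Corollary 2.16]{FLZ}. The lines spanned by the classes of these bundles are dense in $\fL$. So $Z_\sigma\in\U(n)$ by the support property.

Let $D=0\times E^{n-1}$. The plane spanned by $\OO$ and $\OO_D$ lies in $\fL$, and so the sign of $\Im(Z(\OO_D)/Z(\OO))$ separates the two components of $\U(n)$. It is positive on $\U^+(n)$. The sheaf $\OO_D$ is stable, being a partial Fourier-Mukai transform of a line bundle, and there are non-zero maps $\OO\to\OO_D$ and $\OO_D\to\OO[1]$. Hence $Z_\sigma\in\U^+(n)$. The map is injective by \cite[Theorem 1.1]{LMP} and a local isomorphism by \cite{Bri1}.

For the last claim (compare \cite{Hai}) view $Z\in\U^+(n)$ as a form $\sum\Omega^{n-k,k}$ on $\C^n$. For Lagrangian $\ell$, the polynomial $\sum\Omega^{n-k,k}(\ell)\zeta^k$ has no zero on the unit circle, as one sees by rotating $\ell$. Its number of zeros in the disc is constant on $\U^+(n)$, and so is zero. Therefore $\sum t^k\Omega^{n-k,k}$, $0\le t\le1$, retracts $\U^+(n)$ onto $\C^*dz_1\wedge\dots\wedge dz_n$.
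\end{proof}

\subsection{Toric models}
The hyperplanes $w\cdot x\in\Z$ cut out a unimodular triangulation of $\R^n$. The cone over it is the fan of a smooth toric variety $\X$ with character lattice $M=\Z^n\times\Z$. We regard $y=(p,t)\in M_\R$ as the function $y(x)=p\cdot x+t$. A simplex $\tau$ gives an affine chart $U_\tau$ and a closed stratum $V_\tau$. The monomial $T=(0,1)$ has divisor $\X_0=\sum_{x\in\Z^n}V_x$.

For $h:\Z^n\to\Z$ put $F(h)=F\otimes\OO(\sum h(x)V_x)$. There are maps $F(h)\to F(h')$ for $h\le h'$. For a constant $\lambda\ge0$ we denote $F(-\lambda)\to F$ by $T^\lambda$ and its cone by $F/T^\lambda$. Twisting by a constant only changes the equivariant structure.

Let $\widehat\X$ be the completion along $\X_0$ and let $\Gamma=3\Z^n$. By \cite{Mum}, $\Y=\widehat\X/\Gamma$ algebraizes to a regular scheme, flat and projective over $\C[[T]]$. Its generic fibre is the $n$th power of the Tate curve with period $T^3$. For $n=1$ it is a plane cubic degenerating to a triangle. The characters $w$ embed $\Y$ in a fibre product $\W$ of such cubics; the factor $3$ makes this map injective. Put $\LL_a=\bigotimes w^*\OO(1)^{n_w}$, which pulls back to $\OO(h_a)$. The bundle $\LL=\LL_{a_0}$ gives the Segre embedding $\Y\subset\W\subset\PP^r_{\C[[T]]}$.

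For $m\ge1$ let $M_m=m\Z^n\times m^2\Z$, and let $N_m$ be the finite subgroup of the torus with character group $M/M_m$. It is normalized by $m\Gamma$ and commutes with $m^2\Gamma$. Put
\[
\Y_m=[\widehat\X/(N_m\rtimes m\Gamma)],\qquad q=T^{m^2}.
\]
Let $\CC_m$ be the category of bounded coherent complexes on $\Y_m$ supported on the special fibre. Pulling and pushing along the finite \'etale maps $\Y_m\leftarrow\widehat\X/m\Gamma\to\Y$ gives functors $u:\CC_m\to\CC_1$ and $u^\dagger:\CC_1\to\CC_m$. The identity is a direct summand of $u^\dagger u$. Define
\[
H^*(F,a)=H^*(\Y,uF\otimes\LL_a),\qquad H(F)=\bigoplus_{j=0}^rH^*(F,ja_0).
\]
The alternating length of $H^*(F,a)$ is a polynomial in $a$ of degree $\le n$.

Let $\CC_m^c$ be the category of bounded $N_m$-equivariant coherent complexes on $\X$ with compact support in $\X_0$. Summing translates gives $\iota:\CC_m^c\to\CC_m$. Then $H^*(\iota B,a)=H^*(\X,B(h_a))$, which is graded by the weights $(p,t)\in M/M_m$.

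The \emph{size} of $F\in\CC_m$ is
\[
s(F)=\sum_{x\in\Z^n/m\Gamma}s_x(F),\qquad s_x(F)=\sum_{j=0}^r\dim H^*(V_x,F(h_{ja_0})|_{V_x}).
\]
We put $s(B)=s(\iota B)$. We say that $h$ has \emph{bounded second differences} if, on the star of each vertex, it differs from an element of $M$ by a bounded amount.

\begin{lem}\label{size}
We have the following.
\begin{enumerate}
\item If $h$ has bounded second differences and $x\in\tau$, then $\dim H^*(V_\tau,F(h)|_{V_\tau})\le Cs_x(F)$.
\item $\gen H^*(F,a)\le C_as(F)$, $s(F)\le C\gen H(F)$, and $\length H^*(F,a)\le C_a\length H(F)$.
\item There is $c$ such that, for any $F\in\CC_1$, the map $T^c:F\to F$ factors through an iterated extension of at most $c$ objects $\LL^i\otimes_{\C[[T]]}\RG(F\otimes\LL^j)[l]$ with $0\le i,j\le r$ and $|l|\le c$.
\end{enumerate}
\end{lem}
\begin{proof}
The bundles $\LL^0,\dots,\LL^r$ generate the perfect complexes on any scheme finite over $\PP^r$. In (i) only finitely many pairs $(V_\tau\subset V_x,\OO(h)|_{V_\tau})$ occur, so (i) follows. For (ii), note that $\length H^*(F/T,a)=2\gen H^*(F,a)$ and $s(F/T)=2s(F)$. The first inequality comes from the resolution
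\begin{equation}\label{strata}
0\to\OO_{\X_0}\to\bigoplus_{\dim\tau=0}\OO_{V_\tau}\to\bigoplus_{\dim\tau=1}\OO_{V_\tau}\to\cdots,
\end{equation}
and the others from generation on the regular scheme $\Y$. For (iii), the diagonal of the smooth generic fibre is a summand of an iterated extension of shifts of the $\LL^j\boxtimes\LL^i$. Now clear denominators.
\end{proof}

\subsection{Stability conditions on the models}

\begin{prop}\label{start}
There are $Z_0\in\Hom_\R(\Pol,\C)$ and stability conditions on all the $\CC_m$, invariant under constant twists, whose central charge is $Z_0$ applied to the alternating length of $H^*(F,a)$. Uniformly in $m$, the mass of $F$ is comparable with $\length H(F)$, and bounding the phases of $F$ is equivalent to bounding its amplitude.
\end{prop}
\begin{proof}
We apply \cite[Theorems 1.1, 1.2 and \S1.6]{LLL} to $\Y\subset\W\subset\PP^r_{\C[[T]]}$. It gives a stability condition on $\PP^r_\C$ such that $\dim\Hom(G,F)$ is at most $C_G$ times the mass of $F$. This condition pulls back to the three special fibres, an object being semistable when its direct image is. Each pull-back is part of a stability condition over $\C[[T]]$ in the sense of \cite{BLM}. In particular semistability is open in families. Also, the torsion objects on each of the three schemes carry a stability condition, whose semistable objects are the extensions of semistable objects of one phase on the special fibre \cite[\S\S13, 20, 21]{BLM}. The central charge is a linear combination of the $\chi(F\otimes\LL^j)$. For $m=1$, the last sentence of the proposition follows from the bound on $\Hom$ and Beilinson's resolution.

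For general $m$ we declare $F$ to be semistable when $uF$ is. To see that this is a stability condition we use two facts. First, a stability condition invariant under a finite group induces one on the equivariant category \cite[Theorem 4.8]{PPZ}. Second, a connected algebraic group of automorphisms or line bundles preserves any stability condition pulled back from $\PP^r$ along a finite map (compare \cite[Theorem 3.5.1]{Pol}). Indeed, let $F$ be semistable and let $F_i$ be the Harder-Narasimhan (H-N) factors of $g_0F$. By openness, for general $g$ the objects $gg_0F$ and $gF_i$ are semistable with the phases of $F$ and $F_i$. So there is just one factor, and it has the phase of $F$.

Apply both facts to the flat line bundles, which form the connected group $\Hom(\Gamma,\C^*)$. It follows that our stability condition pulls back to $\widehat\X/m^2\Gamma$. In the same way it pulls back to the cover $\W'$ of the special fibre of $\W$ by a product of $3m^2$-gons. The special fibre of $\widehat\X/m^2\Gamma$ maps finitely and $N_m$-equivariantly to $\W'$. On $\W'$ the group $N_m$ acts through the connected group which rescales the sides of the polygons. So the stability condition on $\widehat\X/m^2\Gamma$ is invariant under $(N_m\rtimes m\Gamma)/m^2\Gamma$, and descends to $\CC_m$. The direct image on $\Y$ of the pull-back of $F$ is a sum of flat twists of $uF$. Hence the semistable objects are as declared.
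\end{proof}

\section{The Limit Category}

\subsection{Two estimates}
Call two objects, or two modules, \emph{$\lambda$-close} if, up to twists by constants in $[-\lambda,\lambda]$, there are maps in both directions whose composites are $T^\lambda$. The cones of these maps are killed by $T^{2\lambda}$. Conversely, the source and target of a map whose cone is killed by $T^\lambda$ are $2\lambda$-close. By pulling back and pushing out, an extension of objects $\lambda$-close to $G'$ and $G''$ is $C\lambda$-close to an extension of twists of $G'$ and $G''$.

\begin{lem}\label{clean}
Let $F\in\CC_m$ have a given amplitude and let $\lambda\ge1$. Then $F$ is $C\lambda$-close to an object $F'$ of bounded amplitude with $s(F')\le C\gen_\lambda H(F)$.
\end{lem}
\begin{proof}
Let $N=\gen_\lambda H(F)$. By Lemma \ref{size}(iii) and the remark on extensions, $T^{C\lambda}:uF\to uF$ factors through an object $G$ with $s(G)\le CN$. On the heart with phases in $(\theta,\theta+1]$ put
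\[
\gamma(X)=\Im e^{-i\pi\theta}Z_0(X/TX)=\Im e^{-i\pi\theta}Z_0(\ker T|_X).
\]
The two expressions show that $\gamma$ does not increase on subquotients. On a cohomology object of $G$ it is at most the mass of $G/T$. So $\gamma(T^{C\lambda}X)\le CN$ for any subquotient $X$ of a cohomology object of $F$.

Cut the H-N filtration of $F$ into boundedly many pieces $X$, each with phases in an interval $(\theta+\frac14,\theta+\frac34]$. The image $X'=T^{C\lambda}X$ is a subobject and a quotient of twists of $X$, so its phases lie in the same interval. The kernel and cokernel of $T$ on $X'$ have equal central charges, and have phases in $(\theta,\theta+\frac34]$ and $(\theta+\frac14,\theta+1]$ respectively. Hence their masses are at most $C\gamma(X')$, and $s(X')\le CN$. Reassembling the $X'$ gives $F'$.
\end{proof}

Suppose that $B\in\CC_m^c$ is supported on the $V_x$ with $|x|\le Cm$. Let $H_p$ be the part of $H^*(\X,B(h))$ with weights $(p,*)$. The monomial $(p,t)$ is regular near the support of $B$ once $t\ge Cm|p|$. So $H_p$ and $H_{p'}$ are $Cm|p-p'|$-close. Averaging over nearby $p'$ gives, for any $\varepsilon>0$ and every $p$,
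\begin{equation}\label{lip}
\gen_{\lceil\varepsilon m^2\rceil}H_p\le C_\varepsilon\,m^{-n}\gen H^*(\X,B(h)).
\end{equation}

The map $(p,t)\mapsto(mp,m^2t)$ of characters induces a proper morphism $f_m:\Y_m\to\Y$. It pulls $T$ back to $q$, and so we write $q$ for the parameter on its target. We have $f_{m*}\OO=\OO$, since $f_m$ is locally toric and birational.

\begin{lem}\label{gap}
For large $m$ and $F\in\CC_m$ we have the following.
\begin{enumerate}
\item Given $\varepsilon>0$ there is $\eta>0$ such that $s(F)\le\eta m^n$ implies that $T^{\lfloor\varepsilon m^2\rfloor}$ kills $F$.
\item There is a constant $c$ with $\gen\big(q^cH^*(\Y,f_{m*}F\otimes\LL^j)\big)\le Cm^{-n}s(F)$ for $0\le j\le r$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a smooth partition of unity $g_1,\dots,g_J$ on $\R^n/\Gamma$ with small supports, and an integer $R\ge1$. Twisting by the functions $-\lfloor Rm^2(g_1+\dots+g_i)(x/m)\rfloor$ gives a filtration of $F/q^R$. Its factors are $\iota B_i$, with $B_i$ supported in $|x|\le Cm$ and $s(B_i)\le C_Rs(F)$.

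For (i) take $R=1$ and a small $\varepsilon'$. If $\eta$ is small then the right side of \eqref{lip}, for $B_i(h_{ja_0})$ and $\varepsilon'$, is less than one. So $T^{J\lceil\varepsilon'm^2\rceil}$ kills $H(F/q)\supset H(F)/qH(F)$. It then kills $H(F)$ by Nakayama's lemma. Now use Lemma \ref{size}(iii) and the faithfulness of $u$.

For (ii), $H^*(\Y,f_{m*}\iota B_i\otimes\LL^j)$ is the weight zero part of $H^*(\X,B_i(h))$, for some $h$ with $|h|\le Cm^2$ on the support. The objects $B_i(h)$ and $B_i$ are $Cm^2$-close. So by \eqref{lip} there is $c'$, independent of $R$, such that $q^{c'}$ times this module has at most $C_Rm^{-n}s(F)$ generators. Take $c=Jc'$ and $R=c+1$, and use Nakayama's lemma again.
\end{proof}

\subsection{The category $\D$}
Fix a non-principal ultrafilter on the positive integers. Limits in $m$, and the words ``almost all $m$'', refer to it. Let $\CC$ be the subcategory of the ultraproduct of the $\CC_m$ consisting of the sequences $F=(F_m)$ of uniformly bounded amplitude. For real $c\ge0$, $q^c$ means $T^{\lfloor cm^2\rfloor}$. A sequence has \emph{bounded size} if $s(F_m)=O(m^n)$.

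The objects killed by $q^c$ for every $c>0$ form a thick subcategory. Let $\overline\CC$ be the quotient by it. A morphism in $\overline\CC$ is represented by maps $F_m(-\lambda_m)\to G_m$ with $\lambda_m=o(m^2)$. For a sequence of modules put
\[
\len H=\lim_{c\downarrow0}\lim_m m^{-n-2}\length(q^cH_m).
\]
This is additive. Indeed, for $0\to H'\to H\to H''\to0$, the sum of the lengths of $q^cH'$ and $q^cH''$ lies between the lengths of $q^{2c}H$ and $q^cH$. Define
\[
\|F\|=\len H(F),\qquad \D=\{F\in\overline\CC:\|F\|<\infty\},\qquad v(F)(a)=\sum(-1)^i\len H^i(F,a).
\]
The norm is subadditive on triangles, so $\D$ is a thick subcategory. Call a representative of $F\in\D$ \emph{clean} if $m^{-n-2}\length H(F_m)$ tends to $\|F\|$. Equivalently, $\lim_m m^{-n-2}\length H(F_m/q^c)$ tends to zero with $c$. Cones of maps between clean sequences are clean, and so are representatives of bounded size.

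\begin{prop}\label{limit}
Let $F\in\D$. Then we have the following.
\begin{enumerate}
\item $F$ has a clean representative. Hence $v(F)\in\Pol$ and $|v(F)|\le C\|F\|$.
\item If $\|F/q^c\|=O(c)$ as $c\downarrow0$, then $F$ has a representative of bounded size.
\item $F$ is killed by $q^{1+C\|F\|}$, where $C$ depends on the amplitude. If $\|F\|=0$ then $F=0$.
\end{enumerate}
\end{prop}
\begin{proof}
The function $N(c)=\lim m^{-n}\gen(q^cH(F_m))$ is decreasing and has integral at most $\|F\|$. So $cN(c)\le\|F\|$, and $cN(c)\to0$ as $c\downarrow0$. Lemma \ref{clean} gives a sequence $F^{(c)}$ which is $Ccm^2$-close to $F$, with $\lim m^{-n}s(F^{(c)}_m)\le CN(c)$. Then
\[
\lim m^{-n-2}\length H(F_m^{(c)})\le\|F\|+CcN(c).
\]
Letting $c=c_m$ tend to zero slowly gives a clean representative. By Lemma \ref{size}(ii), $\len H^i(F,a)$ is then a limit of normalized lengths for every $a$, which proves (i). The same construction proves (ii), as $cN(c)\le\|F/q^c\|$. For (iii) apply Lemma \ref{gap}(i) to $F^{(c)}$, with $c$ chosen so that $CN(c)<\eta$.
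\end{proof}

\section{Frames and Reduction to a B-G Type Inequality}

\begin{defn}
Let $Z\in\Hom_\R(\Pol,\C)$. A \emph{$Z$-frame} is a pair $(\A,\B)$ of hearts of bounded t-structures on $\D$, invariant under constant twists, such that:
\begin{enumerate}
\item $\B\subset\langle\A,\A[-1]\rangle$, and the objects of $\A$ have representatives of a fixed amplitude;
\item $\Im Z\ge0$ on $\A$ and $\Re Z\ge0$ on $\B$;
\item $C^{-1}\|F\|\le\mu(F)\le C\|F\|$ for some $C$, where $\mu(F)=\sum_i\Im Z(H^i_\A F)+\sum_i\Re Z(H^i_\B F)$.
\end{enumerate}
\end{defn}

The mass $\mu$ is subadditive on triangles and $\mu(F)\ge|Z(F)|$. The \emph{quadrants} $\Q_2=\A\cap\B[1]$ and $\Q_1=\A\cap\B$ form a torsion pair in $\A$. So every object is filtered by shifts of objects of the quadrants, and $\mu$ is the sum of $|\Re Z|+|\Im Z|$ over the factors. Note that $(\B,\A[-1])$ is an $iZ$-frame with the same mass.

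\begin{prop}\label{frame0}
For every real $\theta$ there is an $e^{i\theta}Z_0$-frame.
\end{prop}
\begin{proof}
Use the stability conditions of Proposition \ref{start}. The mass of an object is $\frac\pi2$ times the average over $\phi$ of $\sum_i\Im e^{-i\pi\phi}Z_0(H^i_\phi)$, where $H^i_\phi$ is its cohomology in the heart with phases in $(\phi,\phi+1]$. Let $F'$ be an H-N truncation of $F$. Then $H^i_\phi F'$ is a subquotient of $H^i_\phi F$. As for $\gamma$ above, it follows that the mass of $F'/T^\lambda$ is at most that of $F/T^\lambda$. So truncations of clean sequences are clean.

Let $\D_{\ge\phi}$ consist of the objects having a clean representative with phases $\ge\phi_m$, for some $\phi_m\to\phi$. Let $\D_{<\phi}$ consist of those having a clean representative $G$ with phases $<\phi$ and with $\|\tau_{\ge\psi}G\|\to0$ as $\psi\uparrow\phi$. A map from the first kind to the second factors through $\tau_{\ge\phi_m}G$. This has norm zero, so the map vanishes. Given a clean $F$, let $\phi_m<\phi$ tend to $\phi$ so slowly that the limiting normalized mass of $\tau_{\ge\phi_m}F$ is the infimum of those of $\tau_{\ge\psi}F$, $\psi<\phi$. Then $\tau_{<\phi_m}F\in\D_{<\phi}$. So we have nested bounded t-structures. Two of them at distance $\frac12$ form a frame, because the quadrant factors are truncations with phases in intervals of length $\frac12+o(1)$.
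\end{proof}

\begin{lem}\label{tilt}
Let $(\A,\B)$ be a $Z$-frame. Let $\beta\in\R$, and let $W:\Pol\to\R$ be linear with $|W(F)|\le\mu(F)/4$ for all $F\in\D$. Put $Z'=Z+W+\beta\Im Z$ and
\begin{align*}
\T&=\{F\in\A:\ \Re Z'\le0\text{ on all quotients of }F\},\\
\F&=\{F\in\A:\ \Re Z'>0\text{ on all non-zero subobjects of }F\}.
\end{align*}
Then $(\T,\F)$ is a torsion pair and $(\A,\langle\F,\T[-1]\rangle)$ is a $Z'$-frame.
\end{lem}
\begin{proof}
Write $R=\Im Z$, $D=-\Re Z$ and $D'=-\Re Z'$. For $F\in\A$ let $D_+(F)$ and $D'_+(F)$ be the suprema of $D$ and $D'$ over the subobjects of $F$. Then $\mu=R+2D_+-D$ on $\A$. Put $\mu'=R+2D'_+-D'$. For $S\subset F$ we have
\begin{equation}\label{sub}
\mu(S)\le R(F)+2D_+(F)-D(S).
\end{equation}
So $D'(S)\le D(S)+\mu(S)/4+|\beta|R(S)\le C\mu(F)$, and $\mu'\le C\mu$. Testing $D'_+$ on the $\Q_2$-part of $F$ gives $\mu'\ge\frac34\mu-|\beta|R$. Since $\mu'\ge R$, we see that $\mu'$ is comparable with the norm.

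We claim that $D'_+(F)$ is attained. Choose $S_j\subset F$ with $D'(S_j)\to D'_+(F)$ and with $R^*=\lim R(S_j)$ as large as possible. We have $D'(S_i+S_j)+D'(S_i\cap S_j)=D'(S_i)+D'(S_j)$. So $D'(S_i+S_j)\to D'_+(F)$ and $R(S_i+S_j)\to R^*$ as $i,j\to\infty$. Hence $\mu'((S_i+S_j)/S_i)\to0$. Thus for $j\ge i$ the maps
\[
S_i\to S_i+S_j\leftarrow S_j,\qquad F/S_i\to F/(S_i+S_j)\leftarrow F/S_j
\]
have cones of norm at most $\varepsilon_i$, where $\varepsilon_i\to0$. Represent these maps, and the maps $S_j\to F$, on clean sequences of a fixed amplitude. Take the diagonal sequence for $j=j(m)$ tending slowly to infinity. We get a triangle $S\to F\to Q$ in $\D$ such that, for every $i$, $S$ is joined to $S_i$ and $Q$ to $F/S_i$ by two maps with cones of norm at most $\varepsilon_i$.

It follows that $v(S)=\lim v(S_j)$. For $X=S$ or $Q$, it also follows that $\Im Z(H^k_\A X)=0$ for $k\ne0$ and $\Re Z(H^k_\B X)=0$ for $k\ne-1,0$. Objects of mass zero vanish. So $X$ has $\A$-cohomology only in degrees $-1,0,1$, with $H^{-1}X\in\Q_1$, $H^1X\in\Q_2$ and $R=0$ on both. Therefore $D'(H^{-1}Q)\le0\le D'(H^1S)$. Moreover $H^{-1}S\cong H^{-2}Q=0$. The image $I$ of $H^0S\to F$ now has $R(I)=R^*$ and
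\[
D'(I)=D'(S)+D'(H^1S)-D'(H^{-1}Q)\ge D'_+(F).
\]
This proves the claim, and $I\in\T$. By the choice of $R^*$, a subobject of $F/I$ with $D'\ge0$ has $\mu'=0$. So $F/I\in\F$. The mass of the new pair is $\sum\mu'(H^i_\A F)$, which is comparable with the norm, as required.
\end{proof}

The next two sections prove the following B-G type inequality. Its point is that the constant $C$ in the definition of a frame does not appear.

\begin{thm}\label{BG}
Let $Z$ be nondegenerate and let $\mu$ be the mass of a $Z$-frame. Then for all $F\in\D$ and $a\in-\Sym_+$,
\[
|v(F)(a)|\le176\,K_a(Z)\,\mu(F).
\]
\end{thm}

\begin{cor}\label{deform}
If a nondegenerate $Z$ has a frame, then so does every functional in the same connected component of the set of nondegenerate functionals.
\end{cor}
\begin{proof}
Finitely many $a\in-\Sym_+$ determine a polynomial in $\Pol$. So on a compact neighbourhood of a path of nondegenerate functionals, we have $|v|\le K\mu$ for all frames, with a single $K$. Lemma \ref{tilt} allows us to change the real part by any $W$ of norm at most $1/(4K)$. Applied to $iZ$, it does the same for the imaginary part. Finitely many such steps reach the end of the path.
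\end{proof}

\section{Constructible Sheaves and Legendrian Cycles}

In this section and the next we fix $Z$, the frame and $a$ as in Theorem \ref{BG}. The constants $C$ may depend on them. Put
\[
\dot\mu(F)=\limsup_{c\downarrow0}\mu(F/q^c)/c .
\]
This is subadditive on triangles and is at most $C\lim m^{-n}s(F_m)$. We use microlocal Morse theory and characteristic cycles \cite[\S5.4, Chapter IX]{KS}, in the semialgebraic setting \cite{SV}.

\subsection{Passing to sheaves and back}
For $B\in\CC_m^c$ let $\kappa B$ be the $M_m$-periodic constructible complex on $M_\R$ with stalks
\[
(\kappa B)_y=\RG(\X,B(\lceil y\rceil))^{N_m}.
\]
Its generization maps are the maps $B(h)\to B(h')$. For $y\in M$ the stalk is the weight $y$ part of $\RG(\X,B)$.

Conversely, a complex of sheaves $Y$ on $M_\R$ defines a torus-equivariant quasi-coherent complex $\Pi Y$. Its sections of weight $y_0$ over $U_\tau$ are
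\[
\RG_c(\{y:y<y_0\text{ on }\tau\};Y)[n+1].
\]
Restrictions and monomials act through inclusions of open sets. For periodic $Y$ we take the weights modulo $M_m$, and obtain an $N_m$-equivariant complex.

Call a semialgebraic constructible $Y$ \emph{admissible} if the non-zero covectors in its microsupport are negative multiples of $\alpha=dt+x\cdot dp$, with the \emph{slopes} $x$ in a compact set. The microsupport then gives an $n$-dimensional Legendrian set in the coordinates $(p,t,x)$. Let $\bM_Y$ be Hausdorff measure on this set, weighted by the total dimension of the microlocal stalk. Let $\Lambda_Y$ be the characteristic cycle. It is an integral cycle whose mass measure is at most $\bM_Y$. On triangles, $\bM_Y$ is subadditive and $\Lambda_Y$ is additive. We always take $\bM_Y$ and $\Lambda_Y$ in the rescaled coordinates $(p/m,t/m^2,x/m)$. In these, $M_\R/M_m$ becomes $\TT=\R^{n+1}/\Z^{n+1}$.

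\begin{lem}\label{ccc}
We have the following.
\begin{enumerate}
\item $\Pi\kappa B\cong B$.
\item $\kappa B$ is admissible, with slopes in the simplices $\tau$ for which $V_\tau$ meets the support of $B$. The total mass of $\bM_{\kappa B}$ over $\TT$ is at most $Cm^{-n}s(B)$.
\item If $Y$ is admissible with compact support then $\Pi Y\in\CC^c_m$. For $b\in\Sym_+$, the weight $y_0$ part of $\RG(\X,\Pi Y(h_b))$ is $\RG_c(P;Y)[n+1]$, where $P=\{y:y<y_0+h_b\text{ on }\Z^n\}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By \v Cech and free resolutions it suffices to treat, compatibly with monomial maps, the direct image of the free module on $U_{\tau'}$ with a generator of weight $y_1$. The functor $\kappa$ sends it to the sum of the $M_m$-translates of the constant sheaf on $\{y>y_1-1\text{ on }\tau'\}$. This open convex set meets $\{y<y_0\text{ on }\tau\}$ exactly when $y_0\ge y_1$ on $\tau\cap\tau'$. To see this, add to $y$ a large affine function separating the two simplices. This is the condition for the module to have a section of weight $y_0$ over $U_\tau$.

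(ii) Near $y_0\in M_\R$, $\lceil y\rceil$ exceeds $\lceil y_0\rceil$ by one at the vertices where $y_0$ is integral and $y>y_0$. Tensor together the sequences $\OO\to\OO(V_x)\to\OO(V_x)|_{V_x}$. We find that near $y_0$ the complex $\kappa B$ is an iterated extension of the complexes
\[
\C_{\{y>y_0\text{ on }\tau\}}\otimes\RG\big(V_\tau,B(\lceil y_0\rceil+1_\tau)|_{V_\tau}\big)^{N_m}.
\]
Here $\tau$ runs through the simplices, possibly empty, on whose vertices $y_0$ is integral. So the Legendrian lies in the union of the sets $(M+\tau^\perp)\times\tau$. At a general point of such a set only the term $\tau$ contributes to the microlocal stalk. Cover $M+\tau^\perp$ by the $M$-translates of a bounded piece of $\tau^\perp$. After rescaling, each translate gives Legendrian volume $O(m^{-n})$. Summing over $M/M_m$ sums over all weights, and so Lemma \ref{size}(i) gives the bound.

(iii) The weight spaces of $\Pi Y(U_\tau)$ have finite dimension. They vanish if $y_0$ is very negative at a vertex of $\tau$, and do not depend on the value at a vertex once it is large. So $\Pi Y$ is coherent. If $\tau$ contains no slope, they all vanish by the microlocal Morse lemma. In particular $\RG_c(M_\R;Y)=0$, and $\Pi Y\in\CC_m^c$.

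Compute cohomology with the cellular \v Cech complex, placing $U_\tau$ in degree $n-\dim\tau$ and including the empty simplex. This amounts to tensoring $Y$ with a complex of sheaves on $M_\R$. Its stalk at $y$ is the reduced chain complex of the full subcomplex on the vertices where $y<y_0+h_b$. The piecewise linear extension of $h_b$ is convex and grows quadratically. So this subcomplex is $\R^n$ if $y\in P$. Otherwise it is a deformation retract of the complement of a non-empty compact convex set. Hence the complex of sheaves is $\C_{M_\R\setminus P}[-1]$, and the formula follows from $\RG_c(M_\R;Y)=0$.
\end{proof}

From now on we use the rescaled coordinates on $M_\R$. Put $\Pi_aY=\iota(\Pi Y(-h_a))$. For $b\in\Sym_+$ and $z\in\R^n$ let
\[
g_{b,z}=t+\tfrac12(p-z)\cdot b^{-1}(p-z).
\]
If $Y$ is admissible with compact support, then $s\mapsto H_c^*(\{g_{b,z}<s\};Y)$ is a finite direct sum of modules supported on bounded intervals. We call these intervals the \emph{bars} of $Y$.

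\begin{lem}\label{class}
Let $Y=(Y_m)$ be admissible complexes on $\R^{n+1}$ with uniformly bounded supports, slopes, amplitudes and masses $|\bM_{Y_m}|$. Suppose that all their bars have length at most $c$. Then $\Pi_aY\in\D$ and $\|\Pi_aY\|\le Cc\lim|\bM_{Y_m}|$. For $b\in\Sym_+$ we have, with a fixed sign,
\[
v(\Pi_aY)(a+b)=\pm\lim\Lambda_{Y_m}\big((t+\tfrac12x\cdot bx)\,\omega_b\big).
\]
\end{lem}
\begin{proof}
We have $H^*(\Pi_aY,a+b)=H^*(\X,\Pi Y(h_b))$. By Lemma \ref{ccc}(iii), its part with weights $(p_0,*)$ is given by the sublevel sets of the Legendre transform of $h_b$, translated by $p_0$ and added to $t$. After rescaling, this function is $g_{b,z}+O(1/m)$ for any bounded $z$ with $z=p_0/m+O(1/m)$. So this part and the module of $g_{b,z}$ are close, up to a shift of $O(1/m)$. For large $|z|$ both vanish by the Morse lemma.

For almost all $z$, the critical points of $g_{b,z}$ are the points of the Legendrian with $p-bx=z$, and there $g_{b,z}=t+\frac12x\cdot bx$. By the Morse inequalities and the area formula, the integral over $z$ of the number of bars is at most $C|\bM_{Y_m}|$. It follows that $\len H^i(\Pi_aY,a+b)$ is the limit of the integral over $z$ of the total length of the bars in the corresponding degree. Taking $b=ja_0-a$ bounds the norm. By the index formula, the alternating sum of the lengths is, up to a fixed sign, the sum of the critical values weighted by the intersection numbers with $\Lambda_{Y_m}$. Integrating over $z$ gives the formula.
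\end{proof}

\subsection{The tangent plane estimate}

\begin{prop}\label{planes}
Let $B_m\in\CC_m^c$ be a sequence of bounded size and amplitude, supported in $|x|\le Cm$ and killed by a fixed power of $q$. Let $\chi_m(p,t)$ be the Euler characteristic of the weight $(p,t)$ part of $H^*(\X,B_m(h_a))$. Then for $\theta>0$,
\[
\lim m^{-n-2}\sum_{(p,t)\in M/M_m}\big|\chi_m(p,t+\lfloor\theta m^2\rfloor)-\chi_m(p,t)\big|\le\theta\,K_a(Z)\,\dot\mu(\iota B).
\]
\end{prop}
\begin{proof}
Put $Y=\kappa(B(h_a))$, so that $\Pi_aY=\iota B$. The cycles $\Lambda_{Y_m}$ have bounded mass and lie in a compact subset of $\TT\times\R^n$. By the Federer-Fleming theorem \cite[4.2.17]{Fed}, their limit $\Lambda$ is an integer rectifiable cycle. It annihilates $\alpha$ and $d\alpha$. So its approximate tangent planes project isomorphically onto Lagrangian planes in the coordinates $(p,x)$.

Let $\pr$ be the projection to $\TT$, and let $\bM=\lim\pr_*\bM_{Y_m}$. Define a constant complex $n$-form by $\Omega(\ell)=Z(a'\mapsto\omega_{a'-a}(\ell))$. On Lagrangian planes we have
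\begin{equation}\label{pointwise}
|\omega_0(\ell)|\le K_a(Z)\,|\Omega(\ell)|.
\end{equation}

\emph{Step 1. The total variation of the measure $\nu=\pr_*(\Lambda\llcorner\Omega)$ is at most $\dot\mu(\iota B)$.}

For a semialgebraic $C^3$ function $g$ with small derivatives, let $Y^g$ be the pull-back of $Y$ by $(p,t)\mapsto(p,t+g(p,t))$. By admissibility, $Y_{(p,t)}=\RG_c(\{p\}\times(-\infty,t);Y)[1]$ on the universal cover. So there are compatible maps $Y^g\to Y^{g'}$ for $g\le g'$, as in \cite{Tam}. On the compactly supported cohomology of sets $\{t<\psi(p)\}$ they are induced by inclusions. In particular $\Pi_a$ takes $Y\to Y^c$ to $q^c$. Here we round $c$ down to $m^{-2}\Z$.

Take a grid on $\TT$ whose walls are $\bM$-null. Choose a semialgebraic $C^3$ function $0\le f_j\le1$ supported inside each box. For small $c>0$ put
\[
Y_j=\Cone(Y\to Y^{cf_j}),\qquad X=\Cone(Y\to Y^c),\qquad Y_j'=\Cone(Y^{c-cf_j}\to Y^c).
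\]
The composite $\bigoplus Y_j\to X\to\bigoplus Y_j'$ is diagonal, because the supports are disjoint. Let $E_j$ be the cone of $Y_j\to Y_j'$. The long exact sequences for $\A$ and $\B$ give
\begin{equation}\label{retract}
\mu(\iota B/q^c)=\mu(\Pi_aX)\ge\sum_j\mu(\Pi_aY_j)-\sum_j\mu(\Pi_aE_j).
\end{equation}

We lift $Y_j$, $Y_j'$ and $E_j$ to compactly supported complexes on $\R^{n+1}$ and apply Lemma \ref{class}. The sublevel modules of $Y$ and $Y^{cf_j}$ are close up to a shift of $c$. So the bars of $Y_j$ have length at most $2c$. The same holds for $Y_j'$, and so the bars of $E_j$ have length at most $4c$. The complex $E_j$ is built from four pull-backs of $Y$, and is supported in the closure of $\{0<f_j<1\}$. Let $L$ be a closed neighbourhood of the union of these closures. For small $c$ we get
\[
\sum_j\mu(\Pi_aE_j)\le Cc\,\bM(L),
\]
with $C$ independent of the $f_j$.

The cycle $\Lambda_{Y_j}$ is the difference between $\Lambda_Y$ and its image under a contact isotopy. The velocity $\xi$ of this isotopy has $\alpha(\xi)=-f_j+O(c)$. We have
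\[
d\big((t+\tfrac12x\cdot bx)\,\omega_b\big)=\alpha\wedge\omega_b ,
\]
and $\alpha$ vanishes on all the cycles involved. So the homotopy formula for currents gives
\[
v(\Pi_aY_j)(a+b)=\pm c\,\Lambda(f_j\omega_b)+O(c^2).
\]
Hence $\mu(\Pi_aY_j)\ge|Z(\Pi_aY_j)|=c|\nu(f_j)|+O(c^2)$. Now \eqref{retract} gives $\dot\mu(\iota B)\ge\sum|\nu(f_j)|-C\bM(L)$. Let the $f_j$ tend to the indicator functions of the boxes, so that $\bM(L)\to0$, and then refine the grid. This proves Step 1.

\emph{Step 2. The mass of $\Lambda\llcorner\omega_0$ is at most $K_a(Z)$ times the total variation of $\nu$.}

By the area formula, the part of $\Lambda$ on which $\omega_0$ vanishes lies over a Lebesgue null set of values of $p$. Discard everything over that set; this does not change $\Lambda\llcorner\omega_0$. Up to a null set, the rest is carried by countably many Lipschitz graphs $p\mapsto(t_i(p),x_i(p))$. Since $\alpha$ vanishes, $x_i=-\nabla t_i$ almost everywhere. Also $\nabla t_i=\nabla t_k$ almost everywhere on $\{t_i=t_k\}$. So $\pr$ is injective off a null set, and there is no cancellation in this part of $\nu$. Now apply \eqref{pointwise}.

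\emph{Step 3.} Let $\chi(Y_m)$ be the stalkwise Euler characteristic. For $y$ in the unit cube of $M$, the object $B_m(\lceil y\rceil)$ has size $O(m^n)$ and is $Cm$-close to $B_m$. So $\chi(Y_m)$ differs from the step function $\chi_m$ by $O(1/m)$ in $L^1(\TT)$. These functions are bounded in $L^1$, and the total variation of $\chi(Y_m)$ is at most $C|\bM_{Y_m}|$. Hence they converge in $L^1$ to a function $\chi$. The index formula on the lines $p=\text{const}$ gives $\partial_t\chi=\pm\pr_*(\Lambda\llcorner\omega_0)$. The left side of the proposition is at most $\theta|\partial_t\chi|(\TT)$, and Steps 1 and 2 complete the proof.
\end{proof}

\section{Proof of the B-G Type Inequality}

We shall cut an object into thin layers. For a thin layer the function $\chi_m$ is supported near a sparse set of values of $t$, so Proposition \ref{planes} bounds its integral. We first make the sparseness precise.

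Let $F$ be a representative of bounded size. For $p\in(\Z/m)^n$ consider the part with weights $(p,*)$ of
\[
\bigoplus_{\emptyset\ne\tau\subset[-3m,6m]^n}H^*(V_\tau,F_m(h_a)|_{V_\tau}).
\]
Let $d_m(p)$ be its dimension, and let $\Phi_m(p)\subset\R/\Z$ be the set of values $t/m^2$ which occur in it. Regard $p$ as uniformly distributed. The mean of $d_m$ is bounded. So $(d_m,\Phi_m)$ converges in law to an integer of finite mean together with a finite set; here finite sets carry the Hausdorff metric. Given $\varepsilon>0$, we can therefore choose the following in turn.
\begin{enumerate}[label=(\alph*)]
\item An integer $N\ge1$ such that the limiting mean of $d_m1_{\{N<d_m\le N'\}}$ is less than $\varepsilon$ for every $N'$.
\item A smooth function $0\le f\le1$, supported inside a cube of side $3$ in $[-3,6]^n$ and equal to $1$ near a compact set $\Sigma$, such that $\lim m^{-n}\sum s_x(F_m)<\varepsilon/N$. The sum is over the $x\in\Z^n/m\Gamma$ with $x/m\notin\Sigma+\Gamma$. For this, take a cube whose boundary carries little of the limiting size.
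\item A number $\rho>0$ with $\rho\|f\|_{C^2}\le1$ such that, for every $\eta>0$, the set $\Phi_m(p)$ lies within $\eta$ of a $4\rho$-separated set with limiting probability greater than $1-\varepsilon/N$.
\end{enumerate}
We call $(N,f,\Sigma,\rho)$ an \emph{$\varepsilon$-datum} for $F$. It can be chosen from a fixed countable set.

\begin{prop}\label{layer}
Let $F'\to F$ be a morphism in $\D$ between sequences of bounded size with a common $\varepsilon$-datum. Suppose that its cone $G$ is killed by $q^\delta$, where $\delta<\rho/100$. Then
\[
|v(G)(a)|\le\delta\big(22\,K_a(Z)\,\dot\mu(G)+C\varepsilon\big),
\]
where $C$ depends only on the frame and on $a$.
\end{prop}
\begin{proof}
After a twist by $o(m^2)$ we may assume that the map is defined in $\CC$, and that $G$ is killed by $q^{2\delta}$ there. Put $h(x)=\lfloor\rho m^2f(x/m)\rfloor$. Its second differences are bounded by an absolute constant. For $X=F,F',G$ there is a triangle $X_1\to X_2\to X_3$ in $\CC_m^c$, where
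\[
X_1=\Cone(X\to X(h))[-1],\quad X_2=\Cone(X(-h)\to X),\quad X_3=\Cone(X(-h)\to X(h)).
\]
Each $G_i$ is killed by $q^{4\delta}$. Up to a constant twist of the second term, $\iota G_1\to\iota G_2$ factors as
\[
\iota G_1\to(G/q^\rho)[-1]\to G\to G/q^\rho\to\iota G_2 .
\]
The two inner maps are a split epimorphism and a split monomorphism. By (b), the cones of the outer maps have size at most $C\varepsilon m^n$, and they are killed by $q^{4\delta}$. Let $I$ be the image of $H^*(G_1(h_a))\to H^*(G_2(h_a))$. We obtain
\begin{equation}\label{cut}
\big|v(G)(a)-\lim m^{-n-2}\chi(I)\big|\le C\varepsilon\delta,\qquad \dot\mu(\iota G_2)\le2\dot\mu(G)+C\varepsilon .
\end{equation}

Fix $0<\eta<\delta$, and use primes for the invariants of $F'$. Call $p$ \emph{good} if:
\begin{itemize}
\item $d_m(p)\le N$ and $d'_m(p)\le N$;
\item $\Phi_m(p)$ and $\Phi'_m(p)$ lie within $\eta/2$ of $4\rho$-separated sets $\Psi$ and $\Psi'$, which we may take to have at most $N$ points;
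\item for the simplices $\tau$ with no vertex in $m\Sigma$, no weight $(p,*)$ occurs in the cohomology of $F_i(h_a)|_{V_\tau}$ or $F'_i(h_a)|_{V_\tau}$.
\end{itemize}
The other values of $p$ have limiting probability at most $C\varepsilon/N$.

By \eqref{strata}, the $p$-part of $H^*(G_2(h_a))$ has at most $2d_m(p)+2d'_m(p)$ generators, apart from those coming from the simplices in the third condition. The latter have mean at most $C\varepsilon/N$. So by (a), the bad $p$ with $d_m,d'_m\le N'$ contribute at most $C\varepsilon\delta$ to the normalized length, for any $N'$. The remaining bad $p$ have probability $O(1/N')$. For any $\theta>0$, their cyclic summands of length at most $\theta m^2$ contribute $O(\theta)$, and by \eqref{lip} the longer ones contribute $O_\theta(1/N')$. Let $N'\to\infty$ and then $\theta\to0$. Altogether the bad $p$ contribute at most $C\varepsilon\delta$.

Let $p$ be good, and measure $t$ in units of $m^2$. Put
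\[
\Psi_1=\Psi\cup(\Psi-\rho),\qquad\Psi_2=\Psi\cup(\Psi+\rho),\qquad\Psi_3=(\Psi-\rho)\cup(\Psi+\rho),
\]
and define $\Psi_i'$ in the same way. Each of these sets is $\rho$-separated. By \eqref{strata}, $T$ acts invertibly on $H^*(G_i(h_a))$ at the weight $(p,t)$ unless $t$ is within $\eta$ of $\Psi_i\cup\Psi_i'$. Discard these values of $t$ and their translates by $-11\delta$. Their total contribution is $O(\eta N^2)$.

Suppose that $H^*(G_i(h_a))$ is non-zero at a remaining weight $(p,t)$. As it is killed by $q^{4\delta}$, the set $\Psi_i\cup\Psi_i'$ has a point within $5\delta$ on each side of $t$. These two points cannot both lie in $\Psi_i'$. So $t$ is within $5\delta$ of $\Psi_i$. No $t$ is that close to all three $\Psi_i$. Hence one of the three groups vanishes at $(p,t)$, and $\chi(I_{p,t})$ is either $0$ or the function $\chi_m(p,t)$ of Proposition \ref{planes} for $B=G_2$. Moreover, if $\chi_m(p,t)\ne0$ then $\chi_m(p,t+11\delta)=0$. Therefore
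\[
|\chi(I_{p,t})|\le|\chi_m(p,t+11\delta)-\chi_m(p,t)| .
\]
Sum over $(p,t)$, let $\eta\to0$, and apply Proposition \ref{planes} and \eqref{cut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BG}]
By filtering $F$, and replacing $Z$ by $-iZ$ for the factors in $\Q_2$, we may assume that $F\in\Q_1$. Apply Lemma \ref{tilt} with $W=0$ and $\beta=1$, and let $\B'=\langle\F,\T[-1]\rangle$. Then $\Q_1\subset\F$ and $\T\subset\Q_2$. So $\B'$ lies in $\langle\A,\A[-1]\rangle$ and in $\langle\B[1],\B\rangle$. Hence in $\B'$ the quotients of an object of $\Q_1$ lie in $\F$, and its subobjects lie in $\B$. In particular the image $F_s\subset F$ of $q^s$ in $\B'$ lies in $\Q_1$. Put
\[
g(s)=\mu(F_s)=(\Re Z+\Im Z)(F_s).
\]
This function is decreasing. It is convex because, for $s'>s$, $F_{s'}/F_{s'+c}$ is a quotient of a twist of $F_s/F_{s+c}$.

Let $S$ and $Q=F_s/F_{s+c}$ be the kernel and cokernel of $q^c$ on $F_s$ in $\B'$. They have the same class. Since $Q\in\F$, its $\Q_2$-part has $|\Re Z|\le\Im Z$. So $\mu(Q)\le(\Re Z+3\Im Z)(Q)$. Similarly $S\in\B$ and $H^1_\A S\in\T$ give $\mu(S)\le(3\Re Z+\Im Z)(S)$. Therefore
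\[
\mu(F_s/q^c)\le\mu(S)+\mu(Q)\le4\big(g(s)-g(s+c)\big).
\]
For $s>0$ it follows that $\dot\mu(F_s)\le4|g'(s)|$, where $g'$ is the right derivative. So $F_s$ has a representative of bounded size, by Proposition \ref{limit}(ii). It also follows that $\psi(s)=v(F_s)(a)$ is locally Lipschitz on $(0,\infty)$. The function $\psi$ is continuous at $0$, because $\|F/F_s\|\le C\|F/q^s\|\to0$. It vanishes for large $s$ by Proposition \ref{limit}(iii).

Fix $\varepsilon$ and choose an $\varepsilon$-datum for each $F_s$. There are only countably many data, and a subset of $\R$ has only countably many points isolated from the right. So for all but countably many $s$, there are arbitrarily small $\delta>0$ such that $F_s$ and $F_{s+\delta}$ have the same datum. We have $\dot\mu(F_s/F_{s+\delta})\le8|g'(s)|$. Hence Proposition \ref{layer} gives
\[
|\psi'(s)|\le176\,K_a(Z)\,|g'(s)|+C\varepsilon
\]
for almost all $s$. Let $\varepsilon\to0$ and integrate over $s$.
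\end{proof}

\section{Stability Conditions on $E^n$}

\subsection{Comparison with the generic fibre}
Let $k$ be the ultrapower of $\C$, and put $O=k[[q]]$ and $K=k((q))$. Let $\Y_O$ be the base change to $O$ of the target of the $f_m$. Let $A$ be its generic fibre, and let $\CC_O\subset D^b(\Y_O)$ be the category of torsion objects. We have $D^b(A)=D^b(\Y_O)[1/q]$, and we write $\E_K$ for the generic fibre of $\E\in D^b(\Y_O)$.

An object or morphism of $\CC_O$ is defined over a finitely generated subalgebra of $k$. Such a subalgebra comes with homomorphisms to $\C$ for almost all $m$. By generic base change, specialization gives a fully faithful exact functor $W\mapsto(W_m)$ from $\CC_O$ to the ultrapower of $\CC_1$. Put $\Theta W=(f_m^*W_m)$, and $\E_R=\Theta(\E/q^R)$ for positive integers $R$.

\begin{lem}\label{theta}
The functor $\Theta$ takes $\CC_O$ to $\D$, and we have the following.
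\begin{enumerate}
\item The maps induced by $\Theta$ on $\Hom$ have kernel and cokernel killed by $q$.
\item $v(\E_R)=R\,v(\E_K)$. The amplitude of $\E_R$ and the norm $\|\E_R/q\|$ are bounded in $R$.
\item Given bounds for the amplitude of $P\in\D$ and for $\|P/q\|$, there is $c$ such that $q^c:P\to P$ factors through some $\Theta W$. Here $W$ is an iterated extension of at most $c$ objects $(\LL^i/q^e)[l]$, with $0\le i\le r$, $|l|\le c$ and $e$ arbitrary.
\end{enumerate}
\end{lem}
\begin{proof}
The bundle $f_m^*\LL^i$ is nef. Suppose that $x/m$ lies in an open $d$-simplex. Counting lattice points in the polytope of its restriction to $V_x$ gives $s_x(f_m^*\LL^i/q)=O(m^{n-d})$. There are $O(m^d)$ such vertices. So $\Theta(\LL^i/q)$ has bounded size and lies in $\D$. The objects $\LL^i/q$ generate $\CC_O$, which proves the first claim.

Part (i) holds because $f_m^*$ is fully faithful and the objects which vanish in $\overline\CC$ are killed by $q$.

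For (ii), Euler characteristics are constant under specialization, so we may compute over $k$. On the generic fibre, the map $\widehat\X/m\Gamma\to\Y$ given by $f_m$ is an isogeny of degree $m^n$ after extending scalars. The pull-back of $\LL_a$ by it is numerically equivalent to the \'etale pull-back of $\LL_a$. So the alternating length of $H^*(f_m^*\E/q^R,a)$ is $Rm^2\cdot m^n\chi(\E_K\otimes\LL_a)$. Also $\E_R/q\cong\E_1\oplus\E_1[1]$.

For (iii), by Lemma \ref{clean} with $\lambda=m^2$ we may assume that $P$ has bounded size. We claim that the cone of the counit $f_m^*f_{m*}P_m\to P_m$ is killed by a fixed power of $q$. Over a toric chart of $\Y$, the bundle $u^\dagger\LL^i$ is a sum of line bundles $\OO(h_{ia_0}+y)$, $y\in M/M_m$. We can choose $y$ so that $|h_{ia_0}+y|\le Cm^2$ there. So on each chart a fixed power of $q$ factors through a trivial bundle, for which the counit is an isomorphism. This proves the claim for $u^\dagger\LL^i$. It follows for $P_m$ from Lemma \ref{size}(iii) for $uP_m$, since $P_m$ is a summand of $u^\dagger uP_m$.

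Now apply Lemma \ref{size}(iii) to $f_{m*}P_m$. At the cost of a fixed power of $q$ we may replace each cohomology module $H$ by $q^cH$. By Lemma \ref{gap}(ii) these are sums of boundedly many cyclic modules. Their lengths are bounded in $m$ by Proposition \ref{limit}(iii). The resulting sequence of extensions comes from $\CC_O$, by full faithfulness.
\end{proof}

\begin{prop}\label{descend}
Suppose that $Z$ has a frame, and that $\Im Z(F)=0$ implies $Z(F)=0$ for $F\in D^b(A)$. Then $Z\circ v$ is the central charge of a stability condition on $D^b(A)$ with the support property for $v$.
\end{prop}
\begin{proof}
Multiplication by $q$ makes $\E_\bullet=(\E_R)$ an ind-object of $\D$. Call a module or an ind-object \emph{negligible} if it is killed by a power of $q$. By Lemma \ref{theta}(i) and the completeness of $O$,
\begin{equation}\label{hom}
\Hom(\E_K,\E'_K)=\Hom(\E_\bullet,\E'_\bullet)[1/q].
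\end{equation}
Let $\bH^i(\E_K)$ be the ind-object $(H^i_\A\E_R)$ of $\A$, taken modulo negligible ones. This is a cohomological functor on $D^b(A)$, and on any object it vanishes for large $|i|$. Define $D^{\le0}$ by the vanishing of $\bH^{>0}$, and $D^{>0}$ by the vanishing of $\bH^{\le0}$.

\emph{Step 1. Orthogonality.} In a bounded range of degrees, a composite of boundedly many maps which vanish on cohomology is zero. So $\E_K\in D^{\le0}$ if and only if there is $c$ with the following property: for each $R$ and all large $R'$, $q^c$ times $\E_R\to\E_{R'}$ factors through an object of $\D^{\le0}_\A$. The same holds for $D^{>0}$. By \eqref{hom}, $\Hom(D^{\le0},D^{>0})=0$.

\emph{Step 2. Truncations.} Put $Q_R=\tau^{>0}_\A\E_R$. Its cohomology objects for $\A$ and $\B$ are quotients of those of $\E_R$. So $\mu(Q_R/q)\le\mu(\E_R/q)$, and Lemma \ref{theta}(iii) applies to all the $Q_R$ with a single $c$. For $\G\in D^b(\Y_O)$ put
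\[
J(\G)=\varinjlim_R\varinjlim_e\Hom(\Theta(\G/q^e),Q_R),
\]
where the inner limit uses the projections $\G/q^{e+1}\to\G/q^e$. This is a cohomological functor, and $J(W)=\Hom(\Theta W,Q_\bullet)$ for $W\in\CC_O$.

By Lemma \ref{theta}, some $q^cJ(\G)$ is a filtered colimit of torsion modules with boundedly many generators. So $J(\G)$ is the sum of a negligible module and $(K/O)^d$, with $d$ finite. The functor $\Hom_O(K,-)$ is exact on such modules and kills just the negligible ones. Hence $\Hom_O(K,J(-))$ is a cohomological functor of finite type on $D^b(A)$. By \cite[Theorem 1.1]{BV} it is represented by some $\E'_K$. Passing to the limit in
\[
0\to J(\G[1])/q^e\to J(\G/q^e)\to\ker(q^e|_{J(\G)})\to0
\]
identifies this functor with $\Hom(\G_\bullet,Q_\bullet)[1/q]$.

A multiple of the universal element is therefore a map $\E'_\bullet\to Q_\bullet$. Define $J'$ like $J$, using $\E'_\bullet$. Then $J'(\G)\to J(\G)$ becomes an isomorphism under $\Hom_O(K,-)$, so it has negligible kernel and cokernel. Apply this to the finitely many $\LL^i[l]$ of Lemma \ref{theta}(iii), and use the five lemma. We find that a single power of $q$ kills the kernel and cokernel of
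\[
\Hom(P,\E'_\bullet)\to\Hom(P,Q_\bullet)
\]
for all $P$ among the $Q_R$ and the $\E'_R$. Hence $\bH^i(\E'_K)\cong(H^i_\A Q_R)$ modulo negligible objects. So $\E'_K\in D^{>0}$. The map $\E_\bullet\to Q_\bullet$ gives a morphism $\E_K\to\E'_K$ which is an isomorphism on $\bH^{>0}$, and its fibre lies in $D^{\le0}$.

We obtain a bounded t-structure with heart $\A^\flat$. In the same way we obtain $\B^\flat$. The criterion in Step 1 shows that $\B^\flat\subset\langle\A^\flat,\A^\flat[-1]\rangle$.

\emph{Step 3. Positivity.} The function $R\mapsto\Im Z(H^i_\A\E_R)$ is subadditive. So $\rho^i=\lim_R\Im Z(H^i_\A\E_R)/R$ exists, and $\Im Z(\E_K)=\sum(-1)^i\rho^i$. Suppose that $\bH^i(\E_K)=0$. For fixed $e$ and large $R$, the image of $H^i_\A\E_e$ in $H^i_\A\E_R$ is killed by a fixed $q^c$. So its $\Im Z$ is at most $\mu(\E_R/q^c)\le C$. The triangles $\E_e\to\E_R\to\E_{R-e}$ then give $\rho^i\le C/e$ for all $e$. Thus $\rho^i=0$.

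The same holds for $\B$. So $\Im Z\ge0$ on $\A^\flat$ and $\Re Z\ge0$ on $\B^\flat$. For $\E_K$ in either quadrant of $\A^\flat$ we get
\begin{equation}\label{support}
|\Re Z(\E_K)|+|\Im Z(\E_K)|=\lim_R\mu(\E_R)/R\ge C^{-1}|v(\E_K)| .
\end{equation}
If this limit is zero, then $\E/q^R$ is killed by $q^{o(R)}$, by Proposition \ref{limit}(iii) and Lemma \ref{theta}(i). This forces $\E_K=0$. So, by the hypothesis, $\Im Z>0$ on the non-zero objects of $\A^\flat$.

The inequality \eqref{sub} holds in $\A^\flat$ with the same proof. Together with \eqref{support}, it shows that the subobjects of a given object on which $\Re Z$ is bounded above have finitely many classes. So H-N polygons have finitely many vertices, and H-N filtrations exist \cite[\S3]{Bay}. The quadrant factors of a semistable object have the same phase as the object. So \eqref{support} gives the support property.
\end{proof}

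\subsection{The stability manifold}

\begin{proof}[Proof of Theorem A]
A stability condition on $A$ extends to $A_{\overline K}$, with the same central charge and support property (\cite{Sos}, \cite[Theorem 14.17]{BLM}). The field $\overline K$ has the cardinality of the continuum, and the $j$-invariant of the Tate curve is transcendental. So there is a field isomorphism $\overline K\cong\C$ taking it to $j(E)$. This identifies the schemes $A_{\overline K}$ and $E^n$, compatibly with $v$. Thus Proposition \ref{descend} produces points of $\Stab(E^n)$.

For any $Z$, all but countably many rotations $e^{i\theta}Z$ satisfy the second hypothesis of that proposition. By Proposition \ref{frame0}, a rotation of $Z_0$ therefore restricts to a central charge on $E^n$. By Proposition \ref{known}, the restriction of $Z_0$ lies in $\U^+(n)$. The functionals on $\Pol$ whose restrictions lie in $\U^+(n)$ are nondegenerate and form a connected set. So all of them have frames, by Corollary \ref{deform}.

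Hence every $Z\in\U^+(n)$ has a rotation which is a central charge, and so $Z$ is one itself. Even shifts give all the possible values of $\phi$. The open embedding of Proposition \ref{known} is therefore surjective, as required.
\end{proof}

\begin{proof}[Proof of Corollary B]
We may assume that $Z(F)=1$ and that $F$ has phase $0$. The set $S=\{\ell\in\fL:Z(\ell)=1\}$ is compact. Suppose that $v(F)$ is not in its convex hull. Then there is a real linear functional $W$ with $W>0$ on $S$ and $W(F)<0$. Any $\ell\in\fL$ with $\Im Z(\ell)=0$ is a real multiple of a point of $S$. So $Z+tW\in\U^+(n)$ for all $t\ge0$. By Theorem A this ray lifts to a path $\sigma_t$ starting at $\sigma$.

The set of $t$ for which $F$ is $\sigma_t$-semistable of phase $0$ is closed. It is also open, because the stable factors of $F$ remain stable nearby and their central charges remain real. So $Z(F)+tW(F)>0$ for all $t\ge0$, which contradicts $W(F)<0$.
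\end{proof}

\end{document}
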